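# Knaster's problem fails generically, with four points in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle all remaining cases of Knaster's problem (1947) and disprove the weak Knaster conjecture. On every sphere there are four points and a smooth real function that is not constant on any rotated copy of them. For maps to $\mathbb R^2$ three points suffice, and for norms seven points suffice. The numbers four and three are optimal on $S^{n-1}$ for $n\ge3$. The maps that give counterexamples form an open dense set. We also disprove Dyson's table conjecture on $S^2$.

## 1. Introduction

For $n\ge2$, $m\ge1$ and $k\ge2$, consider the following statement.

> $K(n,m,k)$: for every continuous $f:S^{n-1}\to\mathbb R^m$ and every $k$-point set $X\subset S^{n-1}$, there is $\rho\in SO(n)$ such that $f$ is constant on $\rho X$.

Knaster [Kn] asked whether $K(n,m,n-m+1)$ holds.

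### Previous results

Hopf [Ho] proved $K(n,n-1,2)$, and Floyd [Fl] proved $K(3,1,3)$. Counterexamples with $m\ge2$ were found by Makeev [Mk], Babenko and Bogatyi [BB], and Chen [Ch].

The first real-valued counterexamples are due to Kashin and Szarek [KS], for very large $n$. Hinrichs and Richter [HR] obtained them for $n=61$ and all $n\ge67$. To our knowledge, the real-valued problem has remained open for $4\le n\le60$ and $62\le n\le66$.

For fixed $m$, all these counterexamples use a number of points that grows with $n$. The *weak Knaster conjecture* asserts that $K(n,m,k)$ holds once $n$ is large enough in terms of $k$ and $m$; see [BK] and the recent survey [Su]. It is motivated by Milman's approach to Dvoretzky's theorem [Mi]. It was open already for $(m,k)=(1,4)$ and $(2,3)$. Bukh and Karasev [BK] proved the conclusion for each non-equatorial triangle, in a dimension that may depend on the triangle.

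Karasev [Ka] found a counterexample with four points on a great circle of $S^2$. This is not a case of Knaster's problem, which allows only three points on $S^2$.

### New results

Say that $f$ **avoids** $X$ if there is no $\rho\in O(n)$ for which $f$ is constant on $\rho X$. Put $c(t)=(\cos t,\sin t,0,\dots,0)$. For $0<\varepsilon<1$ let

$$
\begin{aligned}
X_3(\varepsilon)&=\{c(-\varepsilon),c(0),c(\varepsilon)\},\\
X_4(\varepsilon)&=X_3(\varepsilon)\cup\{-c(0)\},\\
X_7(\varepsilon)&=\{c(j\varepsilon): j=-3,\dots,3\}.
\end{aligned}
$$

Function spaces carry the supremum norm $\|\cdot\|$.

**Theorem 1.** *Let $n\ge2$, and let $(\mathcal F,k)$ be one of the following:*

- *(a) all continuous maps $S^{n-1}\to\mathbb R^m$, where $m\ge2$, with $k=3$;*
- *(b) all continuous functions $S^{n-1}\to\mathbb R$, with $k=4$;*
- *(c) all even continuous functions $S^{n-1}\to\mathbb R$, with $k=7$.*

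*Then the set of $f\in\mathcal F$ that avoid $X_k(\varepsilon)$ for some $\varepsilon$ is open and dense in $\mathcal F$. Moreover, the smooth $f\in\mathcal F$ that avoid $X_k(\varepsilon)$ for all sufficiently small $\varepsilon$ are dense.*

**Corollary 2.** *$K(n,m,k)$ holds if and only if*

$$k=2\text{ and }m\le n-1,\qquad\text{or}\qquad k=3,\ m=1\text{ and }n\ge3.$$

*Thus Knaster's question has a positive answer only in the cases of Hopf and Floyd. In particular, the answer for real functions is negative for every $n\ge4$, and the weak Knaster conjecture is false.*

**Corollary 3.** *For every $n\ge2$ there are norms on $\mathbb R^n$, arbitrarily close to the Euclidean norm, whose restrictions to $S^{n-1}$ avoid a seven-point set. So the weak Knaster conjecture fails even for norms.*

Our last result concerns another four-point problem. Dyson [Dy] proved that every continuous function on $S^2$ is constant on the vertices of some square inscribed in a great circle. The *table conjecture* asserts the same for inscribed squares of each side length in $(0,\sqrt2]$. It is listed as open in [M2] and [N2]. Naseri Sadr [N1] proved it for even functions.

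**Theorem 4.** *For all sufficiently small $\lambda>0$, the polynomial*

$$h_\lambda=z^3-3z+\lambda(x+yz)$$

*is not constant on the vertices of any square of side $2\sqrt3$ inscribed in the sphere $x^2+y^2+z^2=7$. Hence the table conjecture fails on the unit sphere for side length $\sqrt{12/7}$.*

This also refutes the statement for all rectangles claimed in [Gr, Theorem D]. Errors in the intersection-number computations of that paper were pointed out in [M1].

### Method and credit

The open dense form of Theorem 1 follows Matschke [M1, §2.4], who proved the Square Peg conjecture for an open dense set of curves. He starts from Stromquist's condition that, near each point, some linear functional of the curve is strictly increasing. He retains only one consequence of it: at a single fixed scale $\varepsilon$, a certain small configuration, the "special trapezoid", does not occur. Unlike the local condition, this consequence is $C^0$-open.

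Our argument resembles his, one derivative higher. "Strictly increasing" corresponds to "strictly convex", and the special trapezoid to a triple of nearby points on a geodesic with the same image. Matschke goes on to deduce a square by a parity count. For us, the absence of the small configuration is itself the goal.

The new difficulty is density. It is immediate for curves, but here it is not evident that even one map satisfies the local condition. We prove density by a corrugation in the style of Nash and Kuiper [Na, Ku].

The configuration $X_4(\varepsilon)$ and the device of cubing the odd part of a function come from Karasev's example on $S^2$ [Ka]. The splitting into even and odd parts appears earlier in [Ch].

## 2. Exclusion at a fixed scale

**Lemma 5.** *The condition that $f$ avoids $X=\{x_1,\dots,x_k\}$ is open in $(f,x_1,\dots,x_k)$.*

*Proof.* Since $O(n)$ is compact, the quantity

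$$\min_{\rho\in O(n)}\ \max_{i,j}\,|f(\rho x_i)-f(\rho x_j)|$$

depends continuously on $(f,x_1,\dots,x_k)$. It is positive exactly when $f$ avoids $X$. ∎

Taking the union over $\varepsilon$ gives the openness assertions of Theorem 1. It remains to prove the last sentence of that theorem.

Let $(M,g)$ be a closed Riemannian manifold. We regard the Hessian $\nabla^2u$ as a quadratic form, so that $\nabla^2u(\dot\gamma)=(u\circ\gamma)''$ along every geodesic $\gamma$. Products such as $d\theta^2$ and $dv\,dw$ are also quadratic forms.

Call a smooth map $f:M\to\mathbb R^m$ **locally convex along** $Z\subset M$ if for each $x\in Z$ there is a linear functional $\alpha$ on $\mathbb R^m$ such that $\nabla^2(\alpha\circ f)$ is positive definite at $x$.

**Lemma 6.** *Suppose $f$ is locally convex along a compact set $Z$. Then there is $\varepsilon_0>0$ such that, for every $0<\varepsilon<\varepsilon_0$ and every unit-speed geodesic $\gamma$ with $\gamma(0)\in Z$, the values $f(\gamma(-\varepsilon))$, $f(\gamma(0))$, $f(\gamma(\varepsilon))$ are not all equal.*

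*Proof.* The open sets $U_\alpha=\{x:\nabla^2(\alpha\circ f)\text{ is positive definite at }x\}$ cover $Z$. By compactness, there is $\varepsilon_0>0$ such that each ball of radius $\varepsilon_0$ centred on $Z$ lies in one $U_\alpha$. For this $\alpha$, the function $\alpha\circ f\circ\gamma$ is strictly convex on $(-\varepsilon_0,\varepsilon_0)$. So it takes no value three times there. ∎

## 3. The corrugation

No function on a closed manifold has positive definite Hessian everywhere. However, a varying linear combination of two Hessians can be positive definite everywhere. The model on the circle is

$$u=-\tfrac14\cos2t,\qquad v=2\sin t,\qquad w=\sin t,\qquad u''-wv''=1.$$

**Proposition 7.** *Let $M$ be a closed Riemannian manifold, let $u_0,v_0\in C^\infty(M)$, and let $\tau>0$. There are $u,v,w\in C^\infty(M)$ with $\|u-u_0\|,\|v-v_0\|,\|w\|<\tau$ and*

$$\nabla^2u-w\,\nabla^2v\ \ge\ g\quad\text{everywhere on }M.\tag{1}$$

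*If $M=S^{n-1}$, $u_0$ is even and $v_0$ is odd, then $u$ can be taken even and $v,w$ odd.*

*Proof.* Write $B(u,v,w)=\nabla^2u-w\nabla^2v$.

*One step.* Fix smooth functions $u,v,w,\theta$. For $a>0$ and $N\ge1$, put $s=\sin N\theta$ and

$$
\tilde u=u+\frac{2ws}{aN^2}-\frac{\cos2N\theta}{4N^2},\qquad
\tilde v=v+\frac{2s}{aN^2},\qquad
\tilde w=w+as.\tag{2}
$$

For a smooth function $b$ on $M$ and a smooth periodic function $P$ on $\mathbb R$,

$$
\nabla^2\!\left(\frac{b\,P(N\theta)}{N^2}\right)
=bP''(N\theta)\,d\theta^2
+\frac{P'(N\theta)}N\big(2\,db\,d\theta+b\nabla^2\theta\big)
+\frac{P(N\theta)}{N^2}\nabla^2b .
$$

Hence, for fixed $a$ and uniformly on $M$ as $N\to\infty$,

$$
\begin{aligned}
\nabla^2\tilde u&=\nabla^2u+\Big(\cos2N\theta-\frac{2ws}a\Big)d\theta^2+O(1/N),\\
\nabla^2\tilde v&=\nabla^2v-\frac{2s}a\,d\theta^2+O(1/N),\\
\tilde w\,\nabla^2\tilde v&=w\nabla^2v+as\nabla^2v-\Big(\frac{2ws}a+2s^2\Big)d\theta^2+O(1/N).
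\end{aligned}
$$

Subtract the third line from the first. The terms $2ws/a$ cancel, and $\cos2N\theta+2s^2=1$. Therefore

$$B(\tilde u,\tilde v,\tilde w)=B(u,v,w)+d\theta^2-as\,\nabla^2v+O(1/N).\tag{3}$$

The form $\nabla^2v$ does not depend on $a$ or $N$, and $|s|\le1$. Choose first $a$ small and then $N$ large. By (2) and (3), the three functions change arbitrarily little in the supremum norm, while $B$ increases by $d\theta^2$ up to an arbitrarily small uniform error.

*Iteration.* Let $\theta_1,\dots,\theta_r$ be the coordinates of a smooth embedding $M\to\mathbb R^r$. The form $\sum d\theta_i^2$ is positive definite. After scaling the embedding, we may assume

$$\nabla^2u_0+\sum_i d\theta_i^2\ge2g.$$

Start from $(u_0,v_0,0)$ and apply the step with $\theta=\theta_1,\dots,\theta_r$ in turn. At each step, change each function by less than $\tau/r$, and keep the error in $B$ between $-g/r$ and $g/r$. The final triple satisfies (1).

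*Parity.* On the sphere, take each $\theta_i$ to be a multiple of the coordinate $x_i$. Then $s$ is odd and $\cos2N\theta_i$ is even. So (2) preserves the property that $u$ is even and $v,w$ are odd. ∎

## 4. Three and four points

### Proof of Theorem 1(a)

It suffices to approximate a smooth map $f_0=(u_0,v_0,f_3,\dots,f_m)$. Take $u,v,w$ from Proposition 7 and put $f=(u,v,f_3,\dots,f_m)$. This map is arbitrarily close to $f_0$.

Given $x\in S^{n-1}$, let $\alpha(y)=y_1-w(x)y_2$. By (1), the Hessian of $\alpha\circ f$ is positive definite at $x$. So $f$ is locally convex along the whole sphere.

For every $\rho\in O(n)$, the curve $t\mapsto\rho c(t)$ is a unit-speed geodesic. By Lemma 6, $f$ avoids $X_3(\varepsilon)$ for all sufficiently small $\varepsilon$. ∎

### Proof of Theorem 1(b)

It suffices to approximate a smooth function $f_0$. Write $f_0=u_0+v_0$ with $u_0$ even and $v_0$ odd. Take $u$ even and $v,w$ odd as in Proposition 7, and let $C=\max|dw|^2$. For $\sigma>0$ define

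$$\psi(t)=\frac{t^3+C\sigma^2t^2}{t^2+\sigma^2},\qquad f=u-wv+\psi(v).$$

*The function $f$ is close to $f_0$.* We have

$$|\psi(t)-t|=\frac{|C\sigma^2t^2-\sigma^2t|}{t^2+\sigma^2}\le C\sigma^2+\frac\sigma2 .$$

Thus

$$\|f-f_0\|\le2\tau+\tau(\|v_0\|+\tau)+C\sigma^2+\frac\sigma2 .$$

This is as small as we wish if we choose first $\tau$ and then $\sigma$ small.

*Antipodal pairs with equal values.* Since $u$ and $wv$ are even and $v$ is odd,

$$f(x)-f(-x)=\frac{2v(x)^3}{v(x)^2+\sigma^2}.$$

So $f(x)=f(-x)$ exactly when $x$ lies in the compact set $Z=\{v=0\}$.

*The function $f$ is locally convex along $Z$.* We have $\psi'(0)=0$ and $\psi''(0)=2C$. At points of $Z$, therefore,

$$\nabla^2f=\nabla^2u-w\nabla^2v-2\,dw\,dv+2C\,dv^2 .$$

For a unit tangent vector $\xi$,

$$2|dw(\xi)\,dv(\xi)|\le\tfrac12+2\,dw(\xi)^2dv(\xi)^2\le\tfrac12+2C\,dv(\xi)^2 .$$

Together with (1), this gives $\nabla^2f(\xi)\ge\frac12$ for every $x\in Z$ and every unit vector $\xi\in T_xS^{n-1}$.

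*Conclusion.* Take $\varepsilon_0$ from Lemma 6, let $\varepsilon<\varepsilon_0$, and suppose that $f$ is constant on $\rho X_4(\varepsilon)$. Put $\gamma(t)=\rho c(t)$. The equality $f(\gamma(0))=f(-\gamma(0))$ gives $\gamma(0)\in Z$. The equalities $f(\gamma(-\varepsilon))=f(\gamma(0))=f(\gamma(\varepsilon))$ then contradict Lemma 6. ∎

### Proof of Corollary 2

A counterexample remains one if we add points to $X$ or append zero coordinates to $f$. So $K(n,m,k)$ fails in each of the following cases:

- $k\ge4$, by Theorem 1(b);
- $k=3$ and $m\ge2$, by Theorem 1(a);
- $k=3$, $m=1$ and $n=2$, since a coordinate function on the circle takes each value at most twice;
- $k=2$ and $m\ge n$, since the inclusion $S^{n-1}\subset\mathbb R^n$ is injective.

If $k=2$ and $m\le n-1$, the statement follows from Hopf's theorem $K(n,n-1,2)$.

If $k=3$, $m=1$ and $n\ge3$, choose a three-dimensional subspace $E$ containing $X$. Apply Floyd's theorem $K(3,1,3)$ in $E$, and extend the rotation by the identity on $E^\perp$. ∎

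## 5. Even functions and norms

For an even function, an antipodal pair carries no information. Instead, we encode both $u$ and $v$ in a single function.

**Proposition 8.** *Let $u,v,w$ satisfy (1) on a closed Riemannian manifold $M$, and put*

$$f_N=u+N^{-3}\sin(N^2v).$$

*For all sufficiently large $N$, there is no unit-speed geodesic $\gamma$ with $(f_N\circ\gamma)^{(j)}(0)=0$ for all $j\in\{2,4,5,6\}$.*

*Proof.* Suppose such geodesics $\gamma_N$ exist along a sequence $N\to\infty$. Put $U_N=u\circ\gamma_N$ and $V_N=v\circ\gamma_N$. The unit tangent bundle is compact, so the derivatives of $U_N$ and $V_N$ at $0$ of order at most six are bounded independently of $N$.

Rescale by setting

$$L_N=\max\{N,\ N^2|V_N'(0)|\},\qquad \varphi_N(t)=N^2V_N(t/L_N).$$

Then $|\varphi_N'(0)|\le1$, the numbers $\varphi_N''(0)$ are bounded, and $\varphi_N^{(j)}(0)\to0$ for $3\le j\le6$. Passing to a subsequence, we may assume

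$$e^{i\varphi_N(0)}\to\zeta,\qquad\varphi_N'(0)\to p,\qquad\varphi_N''(0)\to q,$$

where $|\zeta|=1$ and $p,q\in\mathbb R$.

Since $\sin\varphi_N(t)=N^3(f_N\circ\gamma_N-U_N)(t/L_N)$, our assumption gives

$$(\sin\varphi_N)^{(j)}(0)=-N^3L_N^{-j}\,U_N^{(j)}(0)\qquad(j=2,4,5,6).\tag{4}$$

For $j=4,5,6$ the right side tends to $0$. Hence $\zeta A_4$, $\zeta A_5$ and $\zeta A_6$ are real, where

$$A_j=\frac{d^j}{dt^j}\Big|_{t=0}e^{i(pt+qt^2/2)}.$$

Direct differentiation gives

$$A_4=p^4-3q^2-6ip^2q,\qquad A_5=10p^3q+i(p^5-15pq^2).$$

The number $A_5\overline{A_4}=(\zeta A_5)\overline{(\zeta A_4)}$ is real, so

$$0=\operatorname{Im}(A_5\overline{A_4})=p\,(p^8+42p^4q^2+45q^4).$$

Thus $p=0$. Then $A_4=-3q^2$ and $A_6=-15iq^3$. Since $A_6\overline{A_4}=45iq^5$ is also real, $q=0$.

Because $p=0$, we have $|\varphi_N'(0)|<1$ for large $N$, which forces $L_N=N$. Consequently

$$V_N''(0)=\varphi_N''(0)\to0.$$

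By (4) with $j=2$,

$$U_N''(0)=-N^{-1}(\sin\varphi_N)''(0)\to0.$$

But (1) says that $U_N''(0)-w(\gamma_N(0))V_N''(0)\ge1$. This is a contradiction. ∎

### Proof of Theorem 1(c)

Even functions on $S^{n-1}$ are the functions on $M=\mathbb{RP}^{n-1}$, and great circles project to geodesics. Let $u_0$ be a smooth function on $M$. Apply Proposition 7 with $v_0=0$, and then Proposition 8. Fix a large $N$ and put $f=f_N$. This function can be made arbitrarily close to $u_0$.

Suppose $f$ fails to avoid $X_7(\varepsilon_l)$ for a sequence $\varepsilon_l\to0$. Then there are unit-speed geodesics $\gamma_l$ such that $f\circ\gamma_l$ takes one value at seven points of $[-3\varepsilon_l,3\varepsilon_l]$. By Rolle's theorem, each of its derivatives of orders $1,\dots,6$ has a zero in that interval.

A subsequence of the initial vectors $\dot\gamma_l(0)$ converges. The limiting geodesic $\gamma$ satisfies $(f\circ\gamma)^{(j)}(0)=0$ for $1\le j\le6$, contradicting Proposition 8. ∎

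### Proof of Corollary 3

Take a smooth even $f$ that avoids some $X_7(\varepsilon)$, and put

$$F_\lambda(x)=|x|\big(1+\lambda f(x/|x|)\big),\qquad F_\lambda(0)=0.$$

For small $\lambda>0$, this function is even, positively homogeneous of degree one, and positive away from $0$.

The Euclidean Hessian of $F_\lambda^2$ is homogeneous of degree zero. It tends uniformly to twice the identity on $\mathbb R^n\setminus\{0\}$ as $\lambda\to0$. So for small $\lambda$ the function $F_\lambda^2$ is convex, the set $\{F_\lambda\le1\}$ is convex, and $F_\lambda$ is a norm. Its restriction $1+\lambda f$ to the sphere avoids $X_7(\varepsilon)$. ∎

## 6. The table conjecture

This section is independent of Sections 3–5. It can be compared with the other argument of Matschke [M1, §2.3], which counts squares modulo two in one separated family and gives no conclusion once the families merge. For a height function on the sphere, the level squares of a given non-maximal size form two circles, one around each pole. We choose a function for which these two families are joined, and then perturb it. That there is no global $\mathbb Z/4$-equivariant obstruction was shown by Hausel, Makai and Szűcs [HMS].

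### Proof of Theorem 4

Every inscribed square of side $2\sqrt3$ has vertex set $\rho X$ for some $\rho\in SO(3)$, where

$$X=\{(\sqrt3\,s_1,\sqrt3\,s_2,1):s_1,s_2=\pm1\}.$$

The values of a function $h$ on $\rho X$ can be written uniquely as

$$c_0+c_1s_1+c_2s_2+c_3s_1s_2.$$

Put $T_h(\rho)=(c_1,c_2,c_3)$. This vector is linear in $h$, and it vanishes exactly when $h$ is constant on $\rho X$.

On $\rho X$ the coordinate $z$ equals $ps_1+qs_2+r$, where $(p/\sqrt3,q/\sqrt3,r)$ is the third row of $\rho$. In particular $p^2+q^2+3r^2=3$. Expanding the cube and using this relation gives

$$
\begin{aligned}
T_{z^3-3z}(\rho)&=\big(p(p^2+3q^2+3r^2-3),\ q(3p^2+q^2+3r^2-3),\ 6pqr\big)\\
&=2pq\,\nu(\rho),
\end{aligned}
$$

where $\nu(\rho)=(q,p,3r)$ is never zero. With $G=T_{x+yz}$ we obtain

$$T_{h_\lambda}=2pq\,\nu+\lambda G.\tag{5}$$

Suppose the theorem is false. Then there are positive $\lambda_l\to0$ and rotations $\rho_l$ with $T_{h_{\lambda_l}}(\rho_l)=0$. By (5), $G(\rho_l)\times\nu(\rho_l)=0$. Passing to a subsequence with $\rho_l\to\rho$, we get

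$$pq=0\quad\text{and}\quad G\times\nu=0\qquad\text{at }\rho.$$

Composing all $\rho_l$ with a quarter turn preserving $X$ if necessary, we may assume that $q=0$ at $\rho$. Then, for some angles $t$ and $\phi$,

$$
\rho=\begin{pmatrix}
\cos\phi\cos t&\sin\phi&-\cos\phi\sin t\\
-\sin\phi\cos t&\cos\phi&\sin\phi\sin t\\
\sin t&0&\cos t
\end{pmatrix}.
$$

On $\rho X$ we therefore have

$$
\begin{aligned}
x&=\sqrt3\,s_1\cos\phi\cos t+\sqrt3\,s_2\sin\phi-\cos\phi\sin t,\\
y&=-\sqrt3\,s_1\sin\phi\cos t+\sqrt3\,s_2\cos\phi+\sin\phi\sin t,\\
z&=\sqrt3\,s_1\sin t+\cos t .
\end{aligned}
$$

Reading off the coefficients of $x+yz$ gives

$$
\begin{aligned}
G_1&=\sqrt3(\cos\phi\cos t-\sin\phi\cos2t),\\
G_2&=\sqrt3(\sin\phi+\cos\phi\cos t),\\
G_3&=3\cos\phi\sin t .
\end{aligned}
$$

The vector $G$ is a multiple of $\nu=(0,\sqrt3\sin t,3\cos t)$. So $G_1=0$ and $\sqrt3\,G_2\cos t-G_3\sin t=0$. These two equations read

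$$\cos\phi\cos t-\sin\phi\cos2t=0,\qquad \sin\phi\cos t+\cos\phi\cos2t=0 .$$

Squaring and adding gives $\cos^2t+\cos^22t=0$. This is impossible, because $\cos t=0$ implies $\cos2t=-1$. ∎

## 7. Remarks

**The configurations need not lie on a great circle.** By Lemma 5 they can be perturbed. The four points can be made linearly independent when $n\ge4$, and the three points when $n\ge3$. In particular, for maps to $\mathbb R^2$, the dimension in the theorem of Bukh and Karasev must depend on the triangle.

**What is not decided here.** Our scale $\varepsilon$ depends on $n$. We do not decide whether a single finite configuration can fail in all dimensions at once. We also do not claim that seven is optimal for norms.
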